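# Mostly Contracting Transfer Matrices and Non-stationary Anderson Localization on the Strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators on a strip of arbitrary finite width whose potential consists of independent random variables that need not be identically distributed. We prove exponential dynamical localization at all energies, assuming only that the laws have a uniformly bounded moment and stay away from point masses. Bernoulli laws and arbitrary bounded backgrounds are allowed. For singular laws, localization was previously available in width one and for identically distributed layers.

The result covers real band operators on $\mathbb Z$ whose outermost diagonal is bounded away from zero, and planar strips whose disorder is confined to one boundary row. It also gives the Hölder continuity of the local density of states.

The main tool is the uniform Kingman theorem for Markov operators of Barrientos and Malicet. It converts information on all stationary environments into contraction of the Lagrangian Grassmannian in each individual environment. The second ingredient is a proof that no Lyapunov exponent vanishes, in which unique continuation replaces the computation of a Zariski closure.

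## 1. Introduction

*We describe the model, state the results and compare them with earlier work.*

### 1.1 From stationary to non-stationary disorder

In one dimension, arbitrarily weak independent noise is expected to localize every state. For the Anderson model on $\mathbb Z$, this was proved by Kunz and Souillard [KS] for laws with a density, and by Carmona, Klein and Martinelli [CKM] for singular laws. Klein, Lacroix and Speis [KLS] treated singular laws on the strip, using the work of Gol'dsheid and Margulis [GM]. Chapman and Stolz [CS] and Macera and Sodin [MS] extended this to more general block operators. These results on singular laws assume identically distributed layers.

It is natural to ask whether independence alone suffices. When the laws have densities, spectral averaging is available and a deterministic background is a lesser obstacle [KS, DLS]. For singular laws, Gorodetski and Kleptsyn [GK2] answered the question in width one, by means of their non-stationary Furstenberg theorem [GK1]. See also Goldsheid [Go].

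To our knowledge, the question has remained open in every width $W\ge2$, even for a Bernoulli potential added to an arbitrary bounded background. The growth theorems of [GK1, Go] concern the norm of a product of matrices, whereas localization on the strip depends on its $W$-th singular value. We answer the question in all widths.

### 1.2 Random band operators

Fix $W\ge1$ and let $\mathbb S=\mathbb Z\times\{1,\dots,W\}$. The points of $\mathbb S$ are called *sites*, and $\{n\}\times\{1,\dots,W\}$ is the $n$-th *layer*. On $\ell^2(\mathbb S)=\ell^2(\mathbb Z;\mathbb C^W)$ consider
$$
(H\psi)_n=B_n\psi_{n+1}+(A_n+V_n)\psi_n+B_{n-1}^{T}\psi_{n-1}. \tag{1.1}
$$
Here $A_n$ is real symmetric, $B_n$ is real invertible, and both are deterministic. The matrix $V_n$ is diagonal, and the entries $V_x$, $x\in\mathbb S$, are independent real random variables with laws $\mu_x$. We fix $M\ge1$ and $0<s\le1$, and always assume
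$$
\|A_n\|,\ \|B_n\|,\ \|B_n^{-1}\|\le M,\qquad \mathbb E|V_x|^s\le M. \tag{1.2}
$$
The operator $H$ is a bounded perturbation of a real diagonal operator. Hence it is self-adjoint, and the finitely supported vectors form a core.

Let $P_n$ be the projection onto the $n$-th layer. The *eigenfunction correlator* of an interval $J$ is
$$
Q_J(m,n)=\sup\{\|P_mf(H)P_n\|:\ f\text{ Borel},\ |f|\le 1_J\}.
$$

### 1.3 Localization

**Theorem A.** *Assume (1.2), and suppose that for some $v>0$*
$$
\mathbb P(|V_x-V'_x|\ge v)\ge v\quad\text{for every }x\in\mathbb S, \tag{1.3}
$$
*where $V'_x$ is an independent copy of $V_x$. Then for every bounded interval $J$ there are $C,\gamma>0$, depending only on $W,M,s,v,J$, such that*
$$
\mathbb E\,Q_J(m,n)\le Ce^{-\gamma|m-n|}\quad\text{for all }m,n\in\mathbb Z. \tag{1.4}
$$
*Almost surely, $H$ has pure point spectrum and all its eigenfunctions decay exponentially.*

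For uniformly bounded potentials, (1.3) amounts to a uniform lower bound on the variances, which is the hypothesis of [GK2]. We do not assume that the hopping graph is connected or that any matrix group is irreducible.

**Corollary I.** *Let $H_0$ be a bounded real symmetric operator on $\ell^2(\mathbb Z)$ with $H_0(x,y)=0$ for $|x-y|>W$ and $\inf_x|H_0(x,x+W)|>0$. Let the $V_x$ be independent, with $\sup_x\mathbb E|V_x|^s<\infty$, and assume (1.3). Then the conclusions of Theorem A hold for $H_0+V$.*

This includes the Anderson–Bernoulli model with any non-trivial real translation-invariant hopping of finite range, at every energy and every disorder strength.

### 1.4 Environments and unique continuation

An *environment* is a collection $\theta=\big((A_n),(B_n),(\mu_x)\big)$ satisfying (1.2). We give laws the weak topology and environments the product topology. The environments then form a compact metrizable space, on which the shift of layers $\sigma$ is a homeomorphism. We write $\mathbb P_\theta$ for the law of $V$.

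A site $x$ is *random* if $\mu_x$ is not a point mass. A *solution* at energy $E$ is a real sequence satisfying $H\psi=E\psi$, with no growth condition.

**Definition 1.1.** An environment has *unique continuation* if, for every $E\in\mathbb R$, the only solution that vanishes at all random sites is zero.

If $\psi$ vanishes at all random sites, then $V\psi$ is deterministic. So the definition does not depend on the realization of $V$.

**Theorem B.** *Let $\mathcal K$ be a compact set of environments with $\sigma\mathcal K=\mathcal K$, all of whose elements have unique continuation. Then the conclusions of Theorem A hold for every $\theta\in\mathcal K$, with $C$ and $\gamma$ depending only on $\mathcal K$ and $J$.*

Each of the first two conditions below defines such a set $\mathcal K$.

(a) *Sparse disorder.* Among any $\ell$ consecutive layers, there are two adjacent ones on which (1.3) holds. Since the $B_n$ are invertible, a solution that vanishes on two adjacent layers is zero.

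(b) *Boundary disorder.* The $B_n$ are diagonal, the $A_n$ are tridiagonal with off-diagonal entries of modulus at least $1/M$, and (1.3) holds on the row $\mathbb Z\times\{1\}$. A solution that vanishes on this row vanishes on each of the following rows in turn.

(c) *Some hypothesis is needed.* Take the standard strip of width three, with potential only on the middle row. On functions that are odd across this row, $H$ acts as the free Laplacian on $\mathbb Z$.

**Corollary II.** *In the setting of Theorem B, for every bounded interval $J$ there are $C,\kappa>0$ such that*
$$
\mathbb E\operatorname{tr}\big(P_n1_{J'}(H)P_n\big)\le C|J'|^\kappa
$$
*for all $\theta\in\mathcal K$, $n\in\mathbb Z$ and intervals $J'\subset J$.*

### 1.5 Mostly contracting transfer matrices

For a sequence $\psi$, put $\Psi_n=(\psi_n,B_{n-1}^T\psi_{n-1})\in\mathbb R^{2W}$. The equation $H\psi=E\psi$ on layer $n$ is equivalent to $\Psi_{n+1}=T_n\Psi_n$, where
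$$
T_n=\begin{pmatrix}B_n^{-1}(E-A_n-V_n)&-B_n^{-1}\\ B_n^T&0\end{pmatrix}.
$$
This matrix preserves the symplectic form $[(p,q),(p',q')]=\langle p,q'\rangle-\langle q,p'\rangle$. In particular $\|T_n^{-1}\|=\|T_n\|$. Set $T_{n,m}=T_{n-1}\cdots T_m$ for $n\ge m$, and $T_{m,n}=T_{n,m}^{-1}$.

Let $\Lambda$ be the compact manifold of Lagrangian subspaces of $\mathbb R^{2W}$. For $T$ symplectic and $L\in\Lambda$, define
$$
\rho(T,L)=\max_{u\in L\setminus\{0\}}\frac{|u|}{|Tu|}.
$$
We have the chain rule
$$
\rho(T'T,L)\le\rho(T',TL)\,\rho(T,L). \tag{1.5}
$$
By (3.3) below, $\rho(T,L)^2$ bounds the local Lipschitz constant at $L$ of the action of $T$ on $\Lambda$.

**Theorem C.** *For a compact set $\mathcal K$ of environments with $\sigma\mathcal K=\mathcal K$, the following are equivalent:*

(i) *every $\theta\in\mathcal K$ has unique continuation;*

(ii) *for every compact interval $J$ there are $\alpha,C,c>0$ such that, for all $\theta\in\mathcal K$, $E\in J$, $L\in\Lambda$ and $m,n\in\mathbb Z$,*
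$$
\mathbb E\,\rho(T_{n,m},L)^\alpha\le Ce^{-c|n-m|}. \tag{1.6}
$$

The proof follows the scheme of Barrientos and Malicet [BM]. They call a random map *mostly contracting* when every stationary measure has negative Lyapunov exponent. They show that this forces contraction on average around every point, including points that no stationary measure sees.

We apply this idea with the environment and the energy included in the state of the Markov chain. A given non-stationary model is then a single point of the state space, while the stationary measures involve only stationary environments. Markov chains that carry a deterministic base in this way also appear in the work of Cai, Duarte and Klein [CDK].

For stationary environments we use Ledrappier's invariance principle [Le]. We compare two orbits with a common past and a common future, as in [BGV, AV]. Changing the potential at one site acts on the solutions with zero exponent by a transvection, and this leads to a contradiction with unique continuation.

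Our constants come from compactness and are not explicit. The proof uses that the hopping is real and uniformly invertible.

**Question.** Does Theorem A hold for complex Hermitian hopping, or without the bound on $B_n^{-1}$?

### Organization of the paper

In §2 we study stationary environments. In §3 we prove Theorem C and deduce a non-concentration estimate. Green's functions are estimated in §4. Theorems A and B and their corollaries are proved in §5. Appendix A states the results on subadditive sequences and invariant measures that we quote.

## 2. Lyapunov exponents in a stationary environment

*We show that no exponent vanishes, and that a fixed Lagrangian subspace is almost surely transverse to the stable subspace. Both proofs change the potential at a single site.*

### 2.1 Setting and notation

Let $\mathcal K$ be as in Theorem B. Fix $E\in\mathbb R$ and an ergodic $\sigma$-invariant probability measure $\mathbf p$ on $\mathcal K$. Equip $\Omega=\mathcal K\times\mathbb R^{\mathbb S}$ with the measure
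$$
\mathbf P=\int\delta_\theta\times\mathbb P_\theta\,d\mathbf p(\theta),
$$
and write $\omega=(\theta,V)$. The shift $\sigma$ on $\Omega$ is ergodic. Indeed, the quantile functions of the $\mu_x$ exhibit it as a factor of the product of $(\sigma,\mathbf p)$ with a Bernoulli shift.

By (1.2), $\log\|T_0\|$ is integrable. Oseledets' theorem gives an invariant splitting
$$
\mathbb R^{2W}=F^u\oplus F^c\oplus F^s,
$$
corresponding to the positive, zero and negative exponents. Put $F^{cs}=F^c\oplus F^s$ and $F^{cu}=F^c\oplus F^u$.

The spaces $F^s$ and $F^{cs}$ are characterized by forward growth. They are therefore measurable with respect to the $\sigma$-algebra $\mathcal B^+$ generated by $\theta$ and $(V_n)_{n\ge0}$. Likewise, $F^u$ and $F^{cu}$ are measurable with respect to $\mathcal B^-$, generated by $\theta$ and $(V_n)_{n<0}$. Invariance of the symplectic form gives $[F^s,F^{cs}]=[F^u,F^{cu}]=0$. In particular, the form is non-degenerate on $F^c$.

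We will use Green's identity, which holds for arbitrary real sequences $\psi,\phi$:
$$
[\Psi_{n+1},\Phi_{n+1}]-[\Psi_n,\Phi_n]=\langle(H\psi)_n,\phi_n\rangle-\langle\psi_n,(H\phi)_n\rangle. \tag{2.1}
$$
For a site $x$, let $V^x$ be obtained from $V$ by replacing $V_x$ with an independent copy. Then $V^x$ has the same law as $V$.

### 2.2 Absence of zero exponents

**Proposition 2.1.** *Almost surely $F^c=\{0\}$.*

*Proof.* Suppose that the almost surely constant dimension of $F^c$ is positive. By Lemma A.3, there is a measurable family of probability measures $\nu_\omega$ on the projective spaces $P(F^c(\omega))$ such that $(T_0)_*\nu_\omega=\nu_{\sigma\omega}$. Let $\nu_\omega^+$ and $\nu_\omega^-$ be the images of $\nu_\omega$ in $P(F^{cs}/F^s)$ and $P(F^{cu}/F^u)$.

**Claim 2.2.** *The family $\nu^\pm$ is $\mathcal B^\pm$-measurable, up to a null set.*

Choose a $\mathcal B^+$-measurable orthonormal frame of $F^{cs}/F^s$ for the quotient norm. In this frame, $T_0$ induces a $\mathcal B^+$-measurable cocycle. Its norm and the norm of its inverse are at most $\|T_0\|$. All its exponents are zero, because the angle between $F^c$ and $F^s$ is subexponential along almost every orbit. Theorem A.2 gives the claim for $\nu^+$. For $\nu^-$, apply the same argument to the cocycle induced by $T_{-1}^{-1}$ on $F^{cu}/F^u$, over $\sigma^{-1}$.

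Let $\mathcal N(\omega)$ be the space of solutions with $\Psi_0\in F^c(\omega)$. These are the solutions that grow subexponentially at both ends. We regard $\nu_\omega$ as a measure on $P(\mathcal N(\omega))$. The constant value of $[\Psi_n,\Phi_n]$ is a symplectic form on $\mathcal N(\omega)$.

Fix a site $x$ in layer $k$, and put $\omega'=(\theta,V^x)$. The points $\sigma^{k+1}\omega$ and $\sigma^{k+1}\omega'$ have the same $\theta$ and the same potential on the non-negative layers. Hence they almost surely have the same $F^s$, $F^{cs}$ and $\nu^+$.

Each $\psi\in\mathcal N(\omega)$ therefore determines a unique $\psi'\in\mathcal N(\omega')$ with $\Psi'_{k+1}-\Psi_{k+1}\in F^s(\sigma^{k+1}\omega)$. Write $\psi'=\iota^+\psi$. Then $\iota^+$ is a symplectic isomorphism, it sends $\nu_\omega$ to $\nu_{\omega'}$, and $\iota^+\psi-\psi$ decays exponentially at $+\infty$.

In the same way, $\sigma^k\omega$ and $\sigma^k\omega'$ have the same $F^u$, $F^{cu}$ and $\nu^-$. We obtain a symplectic isomorphism $\iota^-$ that sends $\nu_\omega$ to $\nu_{\omega'}$, such that $\iota^-\psi-\psi$ decays exponentially at $-\infty$. Thus
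$$
S=(\iota^-)^{-1}\iota^+
$$
is a symplectic automorphism of $\mathcal N(\omega)$ that preserves $\nu_\omega$.

**Claim 2.3.** *If $t=V^x_x-V_x$ is non-zero, then $S\psi=\psi$ if and only if $\psi(x)=0$.*

If $\psi(x)=0$, then $\psi$ is also a solution for $\omega'$. Hence $\iota^+\psi=\iota^-\psi=\psi$.

Conversely, suppose that $\iota^+\psi=\iota^-\psi=\psi'$. Then $\chi=\psi'-\psi$ decays exponentially at both ends. With $H$ the operator of $\omega$, we have
$$
(H-E)\chi=-t\,\psi'(x)\,\delta_x .
$$
Sum (2.1) over $\mathbb Z$ for the pair $\chi,\psi$. The boundary terms vanish, so $t\,\psi'(x)\psi(x)=0$. If $\psi'(x)=0$, then $\chi$ is a solution with initial data in $F^s\cap F^u=\{0\}$, and so $\psi=\psi'$. In either case $\psi(x)=0$, which proves the claim.

Suppose that $t\ne0$ and that evaluation at $x$ is not identically zero on $\mathcal N(\omega)$. By Claim 2.3, there is $\xi\ne0$ with $S\psi=\psi+\psi(x)\xi$. Since $\det S=1$, we have $\xi(x)=0$, and hence
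$$
S^j\psi=\psi+j\,\psi(x)\,\xi .
$$
No point of the projective space with $\psi(x)\ne0$ is recurrent under $S$. By Poincaré recurrence, $\nu_\omega$ gives full measure to $\{\psi(x)=0\}$. This conclusion is trivially true when evaluation at $x$ vanishes identically.

If $x$ is random, then $t\ne0$ with positive conditional probability given $\omega$. By Fubini's theorem, for almost every $\omega$ the measure $\nu_\omega$ gives full measure to $\{\psi(x)=0\}$ for each of the countably many random sites $x$. Some non-zero solution then vanishes at all random sites, which contradicts unique continuation. ∎

### 2.3 Transversality to the stable subspace

**Proposition 2.4.** *For $\mathbf p$-almost every $\theta$ and every $L\in\Lambda$, we have $L\cap F^s=\{0\}$ with $\mathbb P_\theta$-probability one.*

*Proof.* Let $Z_\ell(\theta)$ be the space of data $\Psi_0$ whose solution vanishes at all random sites in the layers $-\ell,\dots,\ell$. It does not depend on the realization of $V$. These spaces decrease with $\ell$, and their intersection is trivial by unique continuation. Hence $Z_\ell(\theta)=\{0\}$ for some $\ell$.

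Call $\theta$ *$(\ell,p)$-good* if $Z_\ell(\theta)=\{0\}$ and every random site $x$ in those layers satisfies $\sup_a\mu_x(\{a\})\le1-p$. For some $\ell$ and $p>0$, the $(\ell,p)$-good environments have positive $\mathbf p$-measure. By ergodicity, for almost every $\theta$ there are arbitrarily large $k$ such that $\sigma^k\theta$ is $(\ell,p)$-good. Fix such a $\theta$, and fix $L$.

Let $K(V)$ be the space of solutions with $\Psi_0\in L$ that decay exponentially at $+\infty$, and put $N(V)=\dim K(V)$. Let $x$ be a site in a non-negative layer. Suppose that $V^x_x\ne V_x$ and that some $\phi\in K(V)$ has $\phi(x)\ne0$.

For $\psi\in K(V^x)$, sum (2.1) over $n\ge0$. The boundary term at $0$ vanishes because $L$ is Lagrangian. We get $\psi(x)\phi(x)=0$, so $\psi(x)=0$ and $\psi\in K(V)$. Therefore $K(V^x)$ is a proper subspace of $K(V)$, and $N(V^x)<N(V)$.

Now let $k>\ell$ be such that $\sigma^k\theta$ is good. Every non-zero solution is non-zero at some random site in the layers $k-\ell,\dots,k+\ell$. Summing over these sites gives
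$$
p\,\mathbb P_\theta(N\ge1)\le\sum_x\mathbb P\big(N(V^x)\ne N(V)\big). \tag{2.2}
$$
The measurable integer-valued function $N$ can be approximated in probability by functions of finitely many coordinates. Hence $\mathbb P(N(V^x)\ne N(V))\to0$ as $x\to\infty$. The sum in (2.2) has at most $(2\ell+1)W$ terms, so letting $k\to\infty$ gives $\mathbb P_\theta(N\ge1)=0$. ∎

**Corollary 2.5.** *There is $\lambda=\lambda(\mathbf p,E)>0$ such that, for $\mathbf p$-almost every $\theta$ and every $L\in\Lambda$,*
$$
\limsup_{n\to\infty}\frac1n\log\rho(T_{n,0},L)\le-\lambda\qquad\mathbb P_\theta\text{-almost surely}.
$$

*Proof.* By Proposition 2.1, $\mathbb R^{2W}=F^u\oplus F^s$. Let $\lambda$ be the smallest positive exponent. By Proposition 2.4, the projection onto $F^u$ along $F^s$ is almost surely injective on $L$. Thus, for each $0<\varepsilon<\lambda$ and all large $n$, we have $|T_{n,0}u|\ge e^{(\lambda-\varepsilon)n}|u|$ for every $u\in L$. ∎

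## 3. Mostly contracting and contraction on average

*The uniform Kingman theorem turns Corollary 2.5 into an estimate at every environment. We then show that the image of a Lagrangian subspace is unlikely to be almost non-transverse to a given one.*

From now on, $C$ and $c$ denote positive constants that may change from line to line. They depend only on $\mathcal K$, on the compact energy interval $J$, and on $\varepsilon$ when that parameter is present. By (1.2),
$$
\mathbb E\|T_n^{\pm1}\|^s\le C. \tag{3.1}
$$

### 3.1 Proof of Theorem C

*(i) implies (ii).* On the compact space $X=\mathcal K\times J\times\Lambda$, define
$$
\mathcal P\varphi(\theta,E,L)=\mathbb E_\theta\,\varphi(\sigma\theta,E,T_0L),\qquad
\varphi_n(\theta,E,L)=\mathbb E_\theta\log\rho(T_{n,0},L).
$$
The laws depend weakly continuously on $\theta$, so $\mathcal P$ is a Markov operator on $C(X)$. We have
$$
|\log\rho(T_{n,0},L)|\le\sum_{i=0}^{n-1}\log\|T_i\| .
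$$
By (3.1), the variables $\frac1n\log\rho(T_{n,0},L)$ are bounded in $L^2$, uniformly in $n$ and in $(\theta,E,L)$. In particular, each $\varphi_n$ is continuous. The chain rule (1.5) and the independence of the layers give
$$
\varphi_{n+m}\le\varphi_n+\mathcal P^n\varphi_m .
$$

Let $\eta$ be an ergodic $\mathcal P$-invariant probability measure. Its marginal on $\mathcal K\times J$ is invariant and ergodic for $\sigma\times\mathrm{id}$. Hence this marginal is $\mathbf p\times\delta_E$, with $\mathbf p$ ergodic. Corollary 2.5, Fubini's theorem and uniform integrability give
$$
\lim_{n\to\infty}\frac1n\int\varphi_n\,d\eta\le-\lambda(\mathbf p,E)<0 .
$$
This is the mostly contracting property. By Theorem A.1, $\lim_n\frac1n\max_X\varphi_n<0$. We may therefore choose $n_0$ such that $\varphi_{n_0}\le-1$ everywhere on $X$.

Put $Y=\log\rho(T_{n_0,0},L)$. By (3.1), $\mathbb E\,Y^2e^{s|Y|/2}\le C$. For $0<\alpha\le s/2$ small enough,
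$$
\mathbb E\,e^{\alpha Y}\le1+\alpha\,\mathbb EY+\alpha^2\,\mathbb E\,Y^2e^{s|Y|/2}\le1-\frac\alpha2
$$
uniformly on $X$. Apply this to successive blocks of $n_0$ layers, conditioning each time on the preceding blocks. Use (1.5) to multiply the bounds and (3.1) for the last incomplete block. This proves (1.6) for $n\ge m$.

For $n<m$, reflect the strip by $\check\psi_n=\psi_{-n}$. The reflected environments again form a compact invariant set with unique continuation. The data are related by $\check\Psi_{1-n}=R_n\Psi_n$, where
$$
R_n(p,q)=\big((B_{n-1}^T)^{-1}q,\ B_{n-1}p\big).
$$
These maps and their inverses are uniformly bounded. They change the sign of the symplectic form, so they preserve $\Lambda$. The forward estimate for the reflected environments thus gives (1.6) for $n<m$. By Jensen's inequality, we may use the smaller of the two exponents $\alpha$ in both directions.

*(ii) implies (i).* Suppose that a non-zero solution vanishes at all random sites. It is then a solution for almost every $V$. Apply (1.6) to a Lagrangian subspace containing $\Psi_0$, and in the opposite direction to one containing $\Psi_n$. Both $|\Psi_0|/|\Psi_n|$ and its reciprocal tend to zero, which is impossible. ∎

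For the rest of the paper, assume (i). With the constants of (1.6), put $\gamma_0=c/(2\alpha)$. Markov's inequality gives, for all $t>0$,
$$
\mathbb P\big(\rho(T_{n,m},L)>t\,e^{-\gamma_0|n-m|}\big)\le Ct^{-\alpha}e^{-c|n-m|}. \tag{3.2}
$$

### 3.2 Angles between Lagrangian subspaces

Let $L,L'\in\Lambda$ have orthonormal bases $(e_i)$ and $(e'_j)$. The singular values of the matrix $([e_i,e'_j])$ are the sines of the principal angles between $L$ and $L'$, because
$$
\operatorname{dist}(u,L')=\max\{|[u,u']|:\ u'\in L',\ |u'|=1\}.
$$
Denote the largest of them by $d(L,L')$, the smallest by $\delta(L,L')$, and their product by $\Delta(L,L')$.

Then $d$ is the distance between the orthogonal projections onto $L$ and $L'$, and $\delta$ is the smallest distance from a unit vector of either space to the other. In particular, $\Delta\le\delta\le d\le1$, and $\delta$ is $1$-Lipschitz in each variable for the metric $d$.

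Let $D(T,L)$ be the factor by which $T$ multiplies volume on $L$.

**Lemma 3.1.** *For $T$ symplectic and $L,L'\in\Lambda$,*
$$
d(TL,TL')\le\rho(T,L)\,\rho(T,L')\,d(L,L'), \tag{3.3}
$$
$$
\Delta(TL,L')\,D(T,L)=\Delta(L,T^{-1}L')\,D(T^{-1},L'), \tag{3.4}
$$
$$
D(T,L')\le\big(1+C\|T\|^{2W}d(L,L')\big)\,D(T,L). \tag{3.5}
$$

*Proof.* The first formula follows from $[Tu,Tu']=[u,u']$. Both sides of (3.4) equal $|\det([Te_i,e'_j])|$. For (3.5), represent $L$ and $L'$ by unit vectors of $\bigwedge^W\mathbb R^{2W}$ at distance at most $C\,d(L,L')$. Then use $\|\bigwedge^WT\|\le\|T\|^W$ and $D(T,L)\ge\|T\|^{-W}$. ∎

### 3.3 Non-concentration

The next proposition is a non-stationary form of the regularity of Furstenberg measures. As in the stationary case [BL, Chapter VI], we derive it from contraction.

**Proposition 3.2.** *For every $\varepsilon>0$ and all $\theta\in\mathcal K$, $E\in J$, $L,L'\in\Lambda$ and $m,n\in\mathbb Z$,*
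$$
\mathbb P\big(\delta(T_{n,m}L,L')\le e^{-\varepsilon|n-m|}\big)\le Ce^{-c|n-m|}.
$$

*Proof.* We may assume that $\varepsilon<\gamma_0$ and that $k=|n-m|$ is large. Write $T=T_{n,m}$. By compactness, there is a finite set $\mathcal L\subset\Lambda$ such that every Lagrangian subspace has $\Delta\ge1/2$ with some member of $\mathcal L$.

Let $U_j$ be the transfer matrix from $n$ over $j$ steps towards $m$, so that $U_k=T^{-1}$. Put $S_j=U_{j+1}U_j^{-1}$, which is a one-step matrix $T_i^{\pm1}$. Let $j_0=\lceil\tau k\rceil$, with $\tau\in(0,1)$ to be chosen. Consider the following conditions:

(a) $\rho(T,L'')\le e^{-\gamma_0k}$ for all $L''\in\mathcal L\cup\{L\}$;

(b) $\rho(U_j,L'')\le e^{-\gamma_0j}$ and $\|S_j\|^{2W}\le e^{\gamma_0j}$, for all $L''\in\mathcal L\cup\{L'\}$ and $j_0\le j<k$;

(c) $\|U_{j_0}\|^{2W}\le e^{\varepsilon k/2}$.

By (3.1) and independence, (c) fails with probability at most $C^{j_0}e^{-s\varepsilon k/(4W)}$. Choose $\tau$ so small that this is exponentially small in $k$. By (3.1) and (3.2), conditions (a) and (b) also fail with exponentially small probability. Assume that all three hold.

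Let $L_2\in\mathcal L$. By (3.3) and (b), $d(U_jL',U_jL_2)\le e^{-2\gamma_0j}$ for $j_0\le j<k$. Apply (3.5) first to $U_{j_0}$ and then to each $S_j$ with $j\ge j_0$. This gives
$$
D(T^{-1},L_2)\le Ce^{\varepsilon k/2}\,D(T^{-1},L')\quad\text{for every }L_2\in\mathcal L. \tag{3.6}
$$

Choose $L_1\in\mathcal L$ with $\Delta(L_1,T^{-1}L')\ge1/2$, and then $L_2\in\mathcal L$ with $\Delta(TL_1,L_2)\ge1/2$. By (3.4) for the pair $L_1,L_2$, we have $D(T,L_1)\le2D(T^{-1},L_2)$. By (3.4) for the pair $L_1,L'$, and by (3.6),
$$
\delta(TL_1,L')\ge\Delta(TL_1,L')\ge\frac{D(T^{-1},L')}{2D(T,L_1)}\ge c\,e^{-\varepsilon k/2}.
$$
Finally, (a) and (3.3) give $d(TL,TL_1)\le e^{-2\gamma_0k}$. Therefore, for large $k$,
$$
\delta(TL,L')\ge c\,e^{-\varepsilon k/2}-e^{-2\gamma_0k}>e^{-\varepsilon k}. \qquad ∎
$$

## 4. Green's function estimates

*We bound the Green's function of a box at a fixed energy. We then show that, with high probability, one of two disjoint boxes is regular at every energy.*

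The two-box formulation is that of von Dreifus and Klein [DK]. As in [JZ, GK2, MS], exponential probability bounds make an induction on scales unnecessary.

### 4.1 Fixed energy

For an integer interval $I=[a,b]$ with $N$ elements, let $H_I$ be the restriction of $H$ to the layers in $I$. Write $G_I(n,k;E)=P_n(H_I-E)^{-1}P_k$.

**Proposition 4.1.** *Let $\varepsilon>0$, $\theta\in\mathcal K$ and $E\in J$. With probability at least $1-Ce^{-cN}$, the energy $E$ is not in $\operatorname{spec}H_I$ and*
$$
\|G_I(n,k;E)\|\le e^{\varepsilon N-\gamma_0|n-k|}\quad\text{for all }n,k\in I .
$$
*On this event, $\|(H_I-E)^{-1}\|\le Ne^{\varepsilon N}$.*

*Proof.* For $a\le n\le b+1$, put
$$
L_n^-=T_{n,a}(\mathbb R^W\times\{0\}),\qquad L_n^+=T_{n,b+1}(\{0\}\times\mathbb R^W),\qquad\delta_n=\delta(L_n^-,L_n^+).
$$
The space $L_n^-$ consists of the data of solutions with $\psi_{a-1}=0$, and it depends only on $V_a,\dots,V_{n-1}$. The space $L_n^+$ corresponds to $\psi_{b+1}=0$, and it depends only on $V_n,\dots,V_b$. The energy $E$ is an eigenvalue of $H_I$ exactly when $\delta_n=0$.

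One of the two products defining $L_n^\pm$ has between $N/2$ and $N$ factors. Conditioning on the other and applying Proposition 3.2, we obtain
$$
\mathbb P\big(\delta_n\le e^{-\varepsilon N/3}\big)\le Ce^{-cN}. \tag{4.1}
$$

Suppose that $E\notin\operatorname{spec}H_I$. Let $f$ be real and supported on layer $k$. Let $\psi=(H_I-E)^{-1}f$, extended by zero. Then $\Psi_n\in L_n^-$ for $a\le n\le k$, and $\Psi_n\in L_n^+$ for $k<n\le b+1$.

Put $u=T_k\Psi_k\in L_{k+1}^-$ and $w=\Psi_{k+1}\in L_{k+1}^+$. The equation on layer $k$ says that $w-u=(B_k^{-1}f,0)$. Hence
$$
|u|,\ |w|\le M|f|/\delta_{k+1}.
$$
The vector $T_{k+1,n}\Psi_n$ equals $u$ for $n\le k$, and $w$ for $n>k$. It follows that
$$
\|G_I(n,k;E)\|\le\frac{M\,\rho(T_{k+1,n},L_n^\pm)}{\delta_{k+1}}, \tag{4.2}
$$
with the sign $-$ for $n\le k$ and the sign $+$ for $n>k$.

In both cases, $L_n^\pm$ is independent of $T_{k+1,n}$. Apply (3.2) with $t=e^{\varepsilon N/3}$, combine it with (4.1), and take a union bound over $n,k\in I$. For large $N$, (4.2) then gives the stated estimate. Small $N$ are absorbed in $C$. The bound on the resolvent follows by summing over rows and columns. ∎

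### 4.2 All energies

Let $I_r(n)=[n-r,n+r]$. Given $\beta>0$, call this box *$E$-regular* if $E\notin\operatorname{spec}H_{I_r(n)}$ and
$$
\|G_{I_r(n)}(n,n\pm r;E)\|\le e^{-\beta r}.
$$

**Proposition 4.2.** *There is $\beta>0$ with the following property. If $\theta\in\mathcal K$, $r\ge1$ and $|m-n|>2r$, then with probability at least $1-Ce^{-\beta r}$, for every $E\in J$ at least one of $I_r(m)$ and $I_r(n)$ is $E$-regular.*

*Proof.* We may assume that $r$ is large. We use Proposition 4.1 on the closed $1$-neighbourhood of $J$, and we note that $N=2r+1\le3r$.

Take $\varepsilon=\gamma_0/6$. At a fixed energy, the Green's function of either box, from its centre to its ends, is at most $e^{-\gamma_0r/2}$ outside an event of probability $Ce^{-c_1r}$. Put $\kappa=\min\{c_1,\gamma_0\}/2$. Choose an $e^{-\kappa r}$-dense subset of $J$ with at most $Ce^{\kappa r}$ points. Outside an event of probability $Ce^{-c_1r/2}$, the bound holds for both boxes at all these points.

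Let $I$ be one of the two boxes. Suppose that $E\in J$ satisfies $\operatorname{dist}(E,\operatorname{spec}H_I)\ge e^{-\kappa r/4}$, and let $E'$ be a nearest point of the chosen subset. The resolvent identity gives
$$
\|(H_I-E)^{-1}-(H_I-E')^{-1}\|\le2e^{-\kappa r/2}.
$$
Thus $I$ is $E$-regular for any $\beta\le\kappa/4$.

If neither box is $E$-regular, it follows that some eigenvalue of $H_{I_r(m)}$ lies within $1$ of $J$ and within $2e^{-\kappa r/4}$ of $\operatorname{spec}H_{I_r(n)}$. The first operator has $WN$ eigenvalues, and they are independent of the second operator. Condition on them and apply Proposition 4.1 with $\varepsilon=\kappa/24$. Since $e^{-\kappa r/8}/N>2e^{-\kappa r/4}$, this event has probability at most $CWNe^{-cr}$. Decreasing $\beta$ if necessary completes the proof. ∎

## 5. Localization and the density of states

*We deduce the statements of the introduction from the estimates of §4.*

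### 5.1 Proof of Theorem B

We may assume that $J$ is open and that $|m-n|\ge3$. Put $r=\lfloor(|m-n|-1)/2\rfloor$. Consider the event of Proposition 4.2 for the closure of $J$.

Let $I$ be a finite interval containing both boxes. Let $(\phi^j)$ be an orthonormal eigenbasis of $H_I$, extended by zero, with eigenvalues $E_j$. If $I_r(n)$ is $E_j$-regular, then solving the eigenvalue equation inside this box gives
$$
|\phi_n^j|\le Me^{-\beta r}\big(|\phi^j_{n-r-1}|+|\phi^j_{n+r+1}|\big).
$$
The same holds with $m$ in place of $n$. Moreover, $\sum_j|\phi^j_k|^2\le W$ for each layer $k$.

Split the eigenvalues in $J$ according to which box is regular, and apply the Cauchy–Schwarz inequality. For $|f|\le1_J$ we get
$$
\|P_mf(H_I)P_n\|\le\sum_{E_j\in J}|\phi^j_m|\,|\phi^j_n|\le4MWe^{-\beta r}.
$$

The event under consideration does not depend on $I$. As $I$ increases to $\mathbb Z$, the operators $H_I$, extended by zero, converge to $H$ in the strong resolvent sense. The last bound therefore holds for $H$ when $f$ is continuous with compact support in $J$. Such functions determine the total variation of a complex measure on $J$, so
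$$
Q_J(m,n)\le4MWe^{-\beta r}.
$$
The complementary event has probability at most $Ce^{-\beta r}$, and $Q_J\le1$. This proves (1.4).

By (1.4), almost surely we have, for every $n$ and every interval $J=(-j,j)$ with $j\in\mathbb N$,
$$
\sum_m e^{\gamma|m-n|/2}\,Q_J(m,n)<\infty , \tag{5.1}
$$
where $\gamma$ depends on $J$. In particular,
$$
\lim_{R\to\infty}\ \sup_{t\in\mathbb R}\sum_{|m|>R}\|P_me^{-itH}1_J(H)P_n\|^2=0 .
$$
By the RAGE theorem [AW, Chapter 2], the range of $1_J(H)P_n$ lies in the pure point subspace. Hence $H$ has pure point spectrum.

Let $\Pi$ be the projection onto an eigenspace. An eigenfunction that vanishes on layers $0$ and $1$ is zero. So the range of $\Pi$ is spanned by the vectors $\Pi\delta_x$, with $x$ in these two layers. Each of these vectors decays exponentially, by (5.1). ∎

### 5.2 Proof of Theorem A and Corollary I

Let $\mathcal K$ be the set of all environments satisfying (1.3). It is shift invariant. It is closed by the portmanteau theorem, since $\{(t,t'):|t-t'|\ge v\}$ is closed. In every element of $\mathcal K$ all sites are random, so unique continuation holds. Theorem A follows from Theorem B.

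For Corollary I, divide $\mathbb Z$ into consecutive blocks of $W$ sites. The operator takes the form (1.1). Each $B_n$ is triangular, with diagonal entries of the form $H_0(x,x+W)$. These entries are bounded away from zero, so (1.2) holds for some $M$. ∎

### 5.3 Proof of Corollary II

Let $J'$ have midpoint $E$ and length at most $h$, where $0<h<1$. Put $r=\lceil\log(1/h)\rceil$ and $I=I_r(n)$.

A unit vector $\phi$ in the range of $1_{J'}(H)$ satisfies $\|(H-E)\phi\|\le h$. If $E\notin\operatorname{spec}H_I$, solving for $\phi$ inside $I$ gives
$$
|\phi_n|\le h\,\|(H_I-E)^{-1}\|+2M\max_\pm\|G_I(n,n\pm r;E)\|.
$$
Apply Proposition 4.1 with $\varepsilon=\min\{\gamma_0,1\}/6$. Outside an event of probability $Ce^{-cr}$, the right-hand side is at most
$$
3r\,h\,e^{r/2}+2Me^{-\gamma_0r/2}\le Ch^{c}.
$$
The result follows, since $\operatorname{tr}(P_n1_{J'}(H)P_n)\le W\|P_n1_{J'}(H)\|^2\le W$. ∎

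## Appendix A. Subadditive sequences and invariant measures

**Theorem A.1** (uniform Kingman theorem [BM, §2.2])**.** *Let $X$ be a compact metric space, and let $\mathcal P$ be a positive linear operator on $C(X)$ with $\mathcal P1=1$. Suppose that $\varphi_n\in C(X)$ satisfy $\varphi_{n+m}\le\varphi_n+\mathcal P^n\varphi_m$. Then*
$$
\lim_{n\to\infty}\frac1n\max_X\varphi_n=\max_\eta\ \lim_{n\to\infty}\frac1n\int\varphi_n\,d\eta ,
$$
*where $\eta$ ranges over the ergodic $\mathcal P$-invariant probability measures. The maximum on the right is attained.*

In the next two statements, $\sigma$ is an invertible ergodic measure-preserving transformation of a standard probability space $\Omega$. The map $A:\Omega\to\mathrm{GL}(d,\mathbb R)$ is measurable, and $\log^+\|A^{\pm1}\|$ are integrable. A measurable family $(\nu_\omega)$ of probability measures on $P(\mathbb R^d)$ is called *invariant* if $A(\omega)_*\nu_\omega=\nu_{\sigma\omega}$ almost surely.

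**Theorem A.2** (invariance principle [Le]; see also [AV] and [Vi, Chapter 7])**.** *Let $\mathcal B$ be a sub-$\sigma$-algebra such that $\sigma^{-1}\mathcal B\subset\mathcal B$ and the translates $\sigma^n\mathcal B$ generate all measurable sets. Suppose that $A$ is $\mathcal B$-measurable and that all its Lyapunov exponents are equal. Then every invariant family is $\mathcal B$-measurable, up to a null set.*

**Lemma A.3** ([Ar, §1.5])**.** *There is at least one invariant family.*

## References

[Ar] L. Arnold, *Random Dynamical Systems*, Springer, 1998.

[AV] A. Avila and M. Viana, Extremal Lyapunov exponents: an invariance principle and applications, *Invent. Math.* 181 (2010).

[AW] M. Aizenman and S. Warzel, *Random Operators*, Graduate Studies in Mathematics 168, AMS, 2015.

[BGV] C. Bonatti, X. Gómez-Mont and M. Viana, Généricité d'exposants de Lyapunov non-nuls pour des produits déterministes de matrices, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 20 (2003).

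[BL] P. Bougerol and J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators*, Birkhäuser, 1985.

[BM] P. G. Barrientos and D. Malicet, *Mostly Contracting Random Maps*, arXiv preprint, 2024.

[CDK] A. Cai, P. Duarte and S. Klein, Mixed random-quasiperiodic cocycles, *Bull. Braz. Math. Soc.* 53 (2022).

[CKM] R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, *Comm. Math. Phys.* 108 (1987).

[CS] J. Chapman and G. Stolz, Localization for random block operators related to the XY spin chain, *Ann. Henri Poincaré* 16 (2015).

[DK] H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, *Comm. Math. Phys.* 124 (1989).

[DLS] F. Delyon, Y. Lévy and B. Souillard, Anderson localization for one- and quasi-one-dimensional systems, *J. Stat. Phys.* 41 (1985).

[GK1] A. Gorodetski and V. Kleptsyn, Non-stationary version of Furstenberg theorem on random matrix products, arXiv:2210.03805.

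[GK2] A. Gorodetski and V. Kleptsyn, Non-stationary Anderson localization, *Comm. Amer. Math. Soc.* 5 (2025).

[GM] I. Gol'dsheid and G. Margulis, Lyapunov indices of a product of random matrices, *Russian Math. Surveys* 44 (1989).

[Go] I. Goldsheid, Exponential growth of products of non-stationary Markov-dependent matrices, *Int. Math. Res. Not.* (2022).

[JZ] S. Jitomirskaya and X. Zhu, Large deviations of the Lyapunov exponent and localization for the 1D Anderson model, *Comm. Math. Phys.* 370 (2019).

[KLS] A. Klein, J. Lacroix and A. Speis, Localization for the Anderson model on a strip with singular potentials, *J. Funct. Anal.* 94 (1990).

[KS] H. Kunz and B. Souillard, Sur le spectre des opérateurs aux différences finies aléatoires, *Comm. Math. Phys.* 78 (1980).

[Le] F. Ledrappier, Positivity of the exponent for stationary sequences of matrices, in *Lyapunov Exponents*, Lecture Notes in Math. 1186, Springer, 1986.

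[MS] D. Macera and S. Sodin, Anderson localisation for quasi-one-dimensional random operators, *Comm. Math. Phys.* 395 (2022).

[Vi] M. Viana, *Lectures on Lyapunov Exponents*, Cambridge University Press, 2014.
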